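\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\ehr}{\operatorname{ehr}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Ehrhart positivity for positroids and polypositroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

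\begin{abstract}
A lattice polytope is Ehrhart positive if all coefficients of its Ehrhart polynomial are positive.
Base polytopes of matroids need not have this property, but Ferroni, Jochemko, and Schr\"oter
conjectured that those of positroids do. The widest earlier case known to us is that of lattice
path matroids. We prove the conjecture, and we prove it for all lattice polypositroids in the sense
of Lam and Postnikov.

The proof gives a formula. The coefficient of $t^k$ is the sum of the volumes of the
$k$-dimensional faces, each weighted by the probability that an explicit random linear function is
maximized on that face. We derive it by a recursion of series and parallel steps, modeled on Lee's
computation of volumes of Boolean quadric polytopes.

We also prove that every coefficient is monotone under inclusion of lattice polypositroids. In
particular, Ferroni's conjectured upper bound, by the coefficients of the uniform matroid, holds
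for all positroids.
\end{abstract}

\maketitle

% ---------------------------------------------------------------------------
\section{Introduction}

Let $P\subset\R^n$ be a lattice polytope. The number $\ehr_P(t)=|tP\cap\Z^n|$ is a polynomial in
the positive integer $t$, and $P$ is \emph{Ehrhart positive} if the coefficients of
$t^0,\dots,t^{\dim P}$ are all positive. The \emph{base polytope} $P_M$ of a matroid $M$ on
$[n]=\{1,\dots,n\}$ is the convex hull of the indicator vectors of its bases. It is a
\emph{generalized permutohedron}: each of its edges is parallel to some $e_i-e_j$\,. De Loera,
Haws, and K\"oppe~\cite{DHK09} conjectured that base polytopes are Ehrhart positive, Castillo and
Liu~\cite{CL18} extended the conjecture to lattice generalized permutohedra, and
Ferroni~\cite{Fer22b} disproved both statements.

A \emph{positroid} is a matroid represented by a real matrix of full row rank whose maximal minors
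are all nonnegative. Ferroni, Jochemko, and Schr\"oter~\cite{FJS22} conjectured that the base
polytope of every positroid is Ehrhart positive. Earlier work established
\begin{itemize}[nosep]
\item positivity for uniform matroids~\cite{Fer21}, minimal matroids~\cite{Fer22a}, matroids of
rank two~\cite{FJS22}, and panhandle matroids~\cite{DMV23};
\item positivity for snake matroids~\cite{FMP25} and then for all lattice path
matroids~\cite{FMP26}, which is the most general case known to us;
\item positivity of the linear coefficient for all lattice generalized permutohedra;
see~\cite{CL21,JR22}.
\end{itemize}
We prove the conjecture, for a larger class of polytopes. Following Lam and
Postnikov~\cite{LP24}, a \emph{polypositroid} is a generalized permutohedron that can be described
by fixing $x_1+\dots+x_n$ and bounding sums of cyclically consecutive coordinates. Base polytopes
of positroids are lattice polypositroids; see~\cite[Section~5]{ARW16}. Our main result,
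Theorem~\ref{thm:main}, states that for every lattice polypositroid
\begin{equation}\label{eq:main}
\ehr_P(t)=\sum_{F}\alpha(F)\vol(F)\,t^{\dim F},
\end{equation}
where $F$ runs over the nonempty faces of $P$ and each $\alpha(F)$ is an explicit positive
probability.

Formulas of the shape~\eqref{eq:main} exist for all lattice polytopes by a theorem of
McMullen~\cite{McM83}, and constructions were given in~\cite{PT04,BV07}. Their weights can be
negative. The plan of proving positivity by way of such a formula is that of Castillo and
Liu~\cite{CL18}, who used the weights of~\cite{BV07}. Our weights are different, and they depend on
the cyclic order of the coordinates.

\subsection*{Approach}
We borrow the scheme by which Lee~\cite{Lee26} computes the volume of the Boolean quadric polytope
of a series-parallel graph. There a volume is treated as the mass of a distribution, and a piece of
the graph is summarized by its \emph{state}, an unnormalized density of the data at its terminals.
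Parallel pieces multiply, and pieces in series are integrated over the coordinate that they share.
The recursion succeeds because states never leave a fixed closed form, in that case a single
polynomial. We use this scheme to prove an identity.

\emph{Labels.} The faces of a polypositroid are parallel to subspaces indexed by noncrossing
partitions of $[n]$. Such a partition determines $n$ cyclic intervals, its \emph{arcs}. We give
each arc a real label, and the labels define a linear function, which selects a face. We weight the
labels by a product density and by the volume of the selected face, and the total mass is then the
right side of~\eqref{eq:main} at $t=1$. The terminals are the elements $1$ and $n$. The two states
of $P$ are the densities of the labels of the arc that starts at $1$ and the arc that ends at $n$.

\emph{Compositions.} A general polypositroid has no series-parallel decomposition, but it has a
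signed one. Sweeping it in the direction $e_1-e_n$ expresses its indicator function through
polyhedra of two kinds: products of two smaller polypositroids, and such products extended by a
ray. These play the roles of parallel and series composition. In both cases the new state depends
only on the states of the two factors (Propositions~\ref{prop:par} and~\ref{prop:ser}). To make the
integrals along the ray converge, we weight each point $x$ by $e^{\ip\xi x}$.

\emph{Closure.} Every state is a logistic density, multiplied by the weighted number of lattice
points of the polytope (Theorem~\ref{thm:state}). This is our counterpart of Lee's single
polynomial. Integrating the state gives~\eqref{eq:main}.

\subsection*{What the formula says}
Each weight $\alpha(F)$ is a product of normalized numbers of linear extensions of posets read off
from the face (Proposition~\ref{prop:weights}). A precedent for this product form is the expansion,
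in~\cite{FMP25}, of an order polynomial in products of linear coefficients. Positivity extends to
the multivariate Ehrhart polynomial of a Minkowski sum (Corollary~\ref{cor:mixed}). The states
carry more information than their total mass, and from their means we deduce that each Ehrhart
coefficient is monotone under inclusion (Theorem~\ref{thm:mono}). This proves, for positroids, the
conjecture of Ferroni~\cite{Fer22a} that the uniform matroid maximizes every coefficient. Finally,
integer systems of difference constraints on outerplanar graphs define Ehrhart positive polytopes
(Corollary~\ref{cor:outer}).

\subsection*{Notation}
For $A\subset[n]$, put $e_A=\sum_{i\in A}e_i$ and $x(A)=\ip{e_A}x$. The \emph{cyclic interval}
$[i,j]$ is $\{i,i+1,\dots,j\}$, with indices modulo $n$; thus $[i,i]=\{i\}$ and $[i,i-1]=[n]$. For a
polyhedron $Q$, we write $\one_Q$ for its indicator function and $\lin Q$ for the linear space
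parallel to its affine hull. The face on which $\ip c\cdot$ is maximal is $Q^c$, which is empty if
there is no maximum. For a polytope, $h_Q(c)=\max_{x\in Q}\ip cx$. Volume on a rational affine
space is normalized so that the parallel integer lattice has covolume $1$, and a point has
volume~$1$.

\subsection*{Organization}
Section~\ref{sec:prelim} collects facts on polypositroids and indicator functions. We define the
states in Section~\ref{sec:states}, compose them in Section~\ref{sec:comp}, and determine them in
Section~\ref{sec:closed}. Section~\ref{sec:formula} contains the main theorem, the combinatorial
form of the weights, and an example. Section~\ref{sec:coeff} treats Minkowski sums, monotonicity,
and outerplanar graphs, and Section~\ref{sec:concl} lists some remaining questions.

% ---------------------------------------------------------------------------
\section{Preliminaries}\label{sec:prelim}

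\subsection{Noncrossing polytopes}
A partition of $[n]$ is \emph{noncrossing} if there are no $i<j<k<l$ with $i,k$ in one block and
$j,l$ in another. Let $\NC(n)$ be the set of these partitions. For any partition $\pi$, put
\[
L_\pi=\{x\in\R^n: x(B)=0\text{ for every block $B$ of }\pi\}.
\]
Its orthogonal complement consists of the vectors that are constant on each block.

\begin{definition}
A lattice polytope $P\subset\R^n$ is \emph{noncrossing} if each nonempty face $F$ has
$\lin F=L_{\pi_F}$ for some $\pi_F\in\NC(n)$.
\end{definition}

A noncrossing polytope is a generalized permutohedron, and $x([n])$ is constant on it. The class is
closed under taking faces, under $x\mapsto-x$, and under rotating or reversing the coordinates.
Whether a lattice polytope belongs to it depends only on its normal fan. We use the same terms for
other ordered index sets, such as $[m+1,n]$. The next lemma is well known for positroids;
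see~\cite{ARW16}.

\begin{lemma}\label{lem:nc}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item Every lattice polypositroid is noncrossing.
\item If $F$ is noncrossing and $e_1-e_n\notin\lin F$, then $F=F_1\times F_2$ for some $1\le m<n$
and noncrossing polytopes $F_1\subset\R^{[1,m]}$ and $F_2\subset\R^{[m+1,n]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For a face $F$, the space $\lin F$ is spanned by edge directions $e_i-e_j$\,, so it equals
$L_\pi$ for some partition $\pi$. The space $L_\pi^\perp$ is spanned by the vectors $e_I$ of the
constraints that are tight on $F$. Each such $I$ is a cyclic interval and a union of blocks. If two
blocks $B$ and $B'$ cross, then a cyclic interval that contains one of them meets the other. So
every vector in $L_\pi^\perp$ takes the same value on $B$ and $B'$, which is false for $e_B$\,.

(b) Let $m$ be the largest element of the block of $1$ in $\pi_F$\,. Then $m<n$, and $[1,m]$ is a
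union of blocks because $\pi_F$ is noncrossing. Hence each edge direction of $F$ is supported in
$[1,m]$ or in $[m+1,n]$. Let $F_1$ and $F_2$ be the two projections of $F$, and let a vertex $v$
maximize $c=(c',c'')$. Along an edge, the function $(c',0)$ either changes as $c$ does or stays
constant, so no edge at $v$ increases it. Thus $v$ maximizes $(c',0)$, and likewise $(0,c'')$. So
$F$ and $F_1\times F_2$ have the same support function. A face of one factor times a vertex of the
other is a face of $F$, so both factors are noncrossing.
\end{proof}

We need the following classical theorem only in Section~\ref{sec:coeff}. Two sets $A,B\subset[n]$
\emph{cross} if $A\cap B$, $A\setminus B$, $B\setminus A$, and $[n]\setminus(A\cup B)$ are all
nonempty.

\begin{theorem}[see~\cite{Fuj05}]\label{thm:cross}
If $Q$ is a generalized permutohedron, then $A\mapsto h_Q(e_A)$ is submodular. Conversely, let
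numbers $\beta_A$ be given for the sets $A$ of a family $\mathcal F$. Suppose that whenever
$A,B\in\mathcal F$ cross, $A\cap B$ and $A\cup B$ lie in $\mathcal F$ and
$\beta_A+\beta_B\ge\beta_{A\cap B}+\beta_{A\cup B}$\,. If
$\{x:x([n])=k,\ x(A)\le\beta_A\text{ for }A\in\mathcal F\}$ is nonempty and bounded, then it is a
generalized permutohedron.
\end{theorem}

\subsection{Indicator functions}
Both lemmas below are standard in the theory of valuations. The second is one step of the
decompositions of Lawrence and Varchenko; see~\cite{Bar08}.

\begin{lemma}\label{lem:face}
If $Q_1,\dots,Q_r$ are polyhedra with $\sum_ka_k\one_{Q_k}=0$, then $\sum_ka_k\one_{Q_k^c}=0$ for
every $c$.
\end{lemma}
\begin{proof}
The Euler characteristic $\chi$ is a linear functional on the span of the indicator functions of
polytopes, equal to $1$ on each nonempty polytope. Fix $x$, and let
$C=\{x':\|x'-x\|_\infty\le\delta,\ \ip c{x'-x}\ge\varepsilon\}$. Choose first $\delta>0$ and then
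$\varepsilon>0$ small. By convexity, $Q_k$ meets $C$ exactly when $x\in Q_k\setminus Q_k^c$\,. Hence
$\one_{Q_k^c}(x)=\one_{Q_k}(x)-\chi(\one_{Q_k}\one_C)$ for every $k$, and the right side is linear
in $\one_{Q_k}$\,.
\end{proof}

\begin{lemma}[sweeping]\label{lem:sweep}
Let $P$ be a polytope, let $r\ne0$, and put $\rho=\R_{\ge0}\,r$. Then $\one_P$ is an integer
combination of the functions $\one_F$ and $\one_{F+\rho}$\,, where $F$ runs over the nonempty faces
of $P$ with $r\notin\lin F$.
\end{lemma}
\begin{proof}
Let $P^\pm$ be the set of $x\in P$ with $x\pm\varepsilon r\notin P$ for all $\varepsilon>0$. Checking
on each line parallel to $r$, we find
\[
\one_P=\one_{P^-+\rho}-\one_{P^++\rho}+\one_{P^+}\,.
\]
If $P^\pm$ meets the relative interior of a face $F$, then $F\subset P^\pm$ and $r\notin\lin F$. So
inclusion-exclusion gives $\one_{P^\pm}=\sum_Fa^\pm_F\one_F$\,, summed over such faces. The map
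$(x,s)\mapsto x+sr$ is injective on $P^\pm\times\R_{\ge0}$\,, and therefore
$\one_{P^\pm+\rho}=\sum_Fa^\pm_F\one_{F+\rho}$\,.
\end{proof}

% ---------------------------------------------------------------------------
\section{Labels and states}\label{sec:states}

We regard $\pi\in\NC(n)$ also as a permutation: $\pi(i)$ is the element that cyclically precedes
$i$ within its block, and $\pi(i)=i$ if the block is $\{i\}$. The \emph{arc} of $i$ is
\[
A_i=[i,\pi(i)],
\]
the shortest cyclic interval that starts at $i$ and contains the block of $i$. Exactly one arc
starts at each element, and exactly one ends there. Given \emph{labels} $y\in\R^n$, put
\[
c_\pi(y)=\sum_{i=1}^ny_i\,e_{A_i}\,.
\]

\begin{lemma}\label{lem:arcs}
Let $\pi\in\NC(n)$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item Each arc is a union of blocks, and $c_\pi(\R^n)+\R e_{[n]}=L_\pi^\perp$\,.
\item If $c=c_\pi(y)$, then $c_i-c_{i-1}=y_i-y_{\pi^{-1}(i-1)}$ for every $i$, modulo $n$.
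\end{enumerate}
\end{lemma}
\begin{proof}
(a) The complement of $A_i$ lies between two cyclically consecutive elements of a block, so it is a
union of blocks. As $i$ runs over a block $B$, these complements partition $[n]\setminus B$. Hence
$e_B=e_{[n]}-\sum_{i\in B}(e_{[n]}-e_{A_i})$.

(b) Only the arc that starts at $i$ and the arc that ends at $i-1$ can contain exactly one of these
two elements. If the two arcs are distinct, they contribute $y_i$ and $-y_{\pi^{-1}(i-1)}$\,. If they
coincide, this arc is $[n]$, and both sides vanish.
\end{proof}

Fix $\xi\in\R^n$, and put
\[
\psi_i(u)=\frac1{2\cosh\bigl((u-\xi_i)/2\bigr)}\,.
\]
Then $\psi_i^2$ is the logistic probability density with mean $\xi_i$\,. From now on,
$\rho=\R_{\ge0}(e_1-e_n)$. We call a polyhedron \emph{admissible} if $x([n])$ is constant on it and
it is either a polytope or, when $\xi_1<\xi_n$\,, the sum of a polytope and $\rho$. For an admissible
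$Q$ and a face $G$ of $Q$, let
\[
S(Q)=\sum_{x\in Q\cap\Z^n}e^{\ip\xi x},\qquad
\II_\pi(G)=\begin{cases}\int_Ge^{\ip\xi x}\,dx,&G\ne\emptyset\text{ and }\lin G=L_\pi\,,\\
0,&\text{otherwise.}\end{cases}
\]
Both quantities are finite.

\begin{definition}[states]
For an admissible $Q$, define a density on $\NC(n)\times\R^n$ by
\[
m_Q(\pi,y)=\II_\pi\bigl(Q^{c_\pi(y)}\bigr)\prod_{i=1}^n\psi_i(y_i)\,\psi_{\pi(i)}(y_i).
\]
The \emph{left state} $\Psi_Q(u)$ is obtained by setting $y_1=u$, integrating $m_Q(\pi,y)$ over the
other labels, and summing over $\pi$. The \emph{right state} $\Psi^*_Q(u)$ is obtained in the same
way by setting $y_{\pi^{-1}(n)}=u$.
\end{definition}

The weight of a label is symmetric in the two ends of its arc. So reversing the coordinates of $Q$
and $\xi$ exchanges the two states. Replacing $(Q,\xi)$ by $(-Q,-\xi)$ replaces $\Psi_Q(u)$ by
$\Psi_Q(-u)$. We apply these symmetries only to polytopes.

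\begin{lemma}\label{lem:linear}
If $Q_1,\dots,Q_r$ are admissible and $\sum_ka_k\one_{Q_k}=0$, then $\sum_ka_k\Psi_{Q_k}=0$ almost
everywhere.
\end{lemma}
\begin{proof}
Fix $\pi$. Let $G$ be a face of some $Q_k$ with $\lin G\not\subset L_\pi$\,. Because
$\lin G\perp e_{[n]}$\,, Lemma~\ref{lem:arcs}(a) shows that $c_\pi(y)\perp\lin G$ only for $y$ in a
proper subspace. Hence, for almost every $y$, each face $Q_k^{c_\pi(y)}$ is contained in a translate
of $L_\pi$\,. Multiply the relation of Lemma~\ref{lem:face} by $e^{\ip\xi x}$, integrate over each of
these translates, and add. This gives $\sum_ka_km_{Q_k}(\pi,y)=0$ for almost every $y$, and Fubini's
theorem finishes the proof.
\end{proof}

% ---------------------------------------------------------------------------
\section{Parallel and series composition}\label{sec:comp}

Let $F=F_1\times F_2$\,, where $F_1\subset\R^{[1,m]}$ and $F_2\subset\R^{[m+1,n]}$ are noncrossing.
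We compute the states of each factor on its own index set, with the restriction of $\xi$. For
noncrossing partitions $\pi_1$ of $[1,m]$ and $\pi_2$ of $[m+1,n]$, let $\pi_1\sqcup\pi_2$ be their
union, and let $\pi_1\vee\pi_2$ be obtained from it by merging the blocks of $1$ and $n$. Both are
noncrossing, and both determine $\pi_1$ and $\pi_2$ by restriction.

\begin{proposition}[parallel composition]\label{prop:par}
For $y=(y',y'')\in\R^{[1,m]}\times\R^{[m+1,n]}$,
\begin{equation}\label{eq:prod}
m_F(\pi_1\sqcup\pi_2,y)=m_{F_1}(\pi_1,y')\,m_{F_2}(\pi_2,y''),
\end{equation}
and $m_F(\pi,\cdot)=0$ for all other $\pi$. Consequently,
\[
\Psi_F(u)=\Psi_{F_1}(u)\int_\R\Psi^*_{F_2}(v)\,dv.
\]
\end{proposition}
\begin{proof}
Every face of $F$ is a product of faces, so only the partitions $\pi=\pi_1\sqcup\pi_2$ contribute. As
a permutation, $\pi$ restricts to $\pi_1$ and $\pi_2$\,. An arc that starts in $[1,m]$ meets $[1,m]$ in
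the corresponding arc of $\pi_1$\,, and it contains either all of $[m+1,n]$ or none of it. The same
holds with the two sides exchanged. So, up to an additive constant on each side, $c_\pi(y)$ restricts
to $c_{\pi_1}(y')$ and $c_{\pi_2}(y'')$. Hence
$F^{c_\pi(y)}=F_1^{c_{\pi_1}(y')}\times F_2^{c_{\pi_2}(y'')}$, and~\eqref{eq:prod} follows.
\end{proof}

\begin{proposition}[series composition]\label{prop:ser}
If $\xi_1<\xi_n$\,, then
\[
\Psi_{F+\rho}(u)=\Psi_{F_1}(u)\int_u^\infty\Psi^*_{F_2}(v)\,dv
+\frac{\psi_1(u)\psi_n(u)}{\xi_n-\xi_1}\int_\R\frac{\Psi_{F_1}(v)\,\Psi^*_{F_2}(v)}{\psi_1(v)\psi_n(v)}\,dv.
\]
\end{proposition}
\begin{proof}
The face $(F+\rho)^c$ is $F^c$ if $c_1<c_n$\,, is $F^c+\rho$ if $c_1=c_n$\,, and is empty otherwise.
We split the sum over $\pi$ into two parts.

\emph{The elements $1$ and $n$ lie in different blocks.} Put $j=\pi^{-1}(n)\ne1$. By
Lemma~\ref{lem:arcs}(b), $c_\pi(y)_1-c_\pi(y)_n=y_1-y_j$\,. So, apart from the null set $y_j=y_1$\,,
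the density $m_{F+\rho}(\pi,y)$ equals $m_F(\pi,y)$ when $y_j>y_1$ and vanishes otherwise.
By~\eqref{eq:prod}, these partitions contribute the first term.

\emph{The elements $1$ and $n$ lie in the same block.} The selected face is $F^{c_\pi(y)}+\rho$, so
only the partitions $\pi=\pi_1\vee\pi_2$ contribute. Put $\sigma=\pi_1\sqcup\pi_2$\,, $l=\sigma(1)$,
and $j=\sigma^{-1}(n)$. Then $\pi(1)=n$ and $\pi(j)=l$, and $\pi$ agrees with $\sigma$ elsewhere. Thus
the arcs $[1,l]$ and $[j,n]$ of $\sigma$ are replaced by their union $[j,l]$ and by $[n]$. Let $v=y_j$\,,
and let $\tilde y$ be $y$ with its first entry changed to $v$. Then
\[
c_\pi(y)=c_\sigma(\tilde y)+y_1e_{[n]}\,,
\]
so $c_\pi(y)$ and $c_\sigma(\tilde y)$ select the same face $G$ of $F$. The lattice $L_\pi\cap\Z^n$ is
the direct sum of $L_\sigma\cap\Z^n$ and $\Z(e_1-e_n)$, and $\lin(G+\rho)=L_\pi$ exactly when
$\lin G=L_\sigma$\,. Integrating along $\rho$ therefore gives
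$\II_\pi(G+\rho)=\II_\sigma(G)/(\xi_n-\xi_1)$. The two changed arcs carry the weight
$\psi_1(y_1)\psi_n(y_1)\psi_j(v)\psi_l(v)$ for $\pi$, and the weight
$\psi_1(v)\psi_l(v)\psi_j(v)\psi_n(v)$ for $\sigma$. Hence
\[
m_{F+\rho}(\pi,y)=\frac{\psi_1(y_1)\psi_n(y_1)}{(\xi_n-\xi_1)\,\psi_1(v)\psi_n(v)}\;m_F(\sigma,\tilde y).
\]
Now apply~\eqref{eq:prod}, integrate over the labels other than $y_1$ and $v$, and sum over $\pi_1$ and
$\pi_2$\,. The factor $m_F(\sigma,\tilde y)$ becomes $\Psi_{F_1}(v)\Psi^*_{F_2}(v)$, and the integral
over $v$ gives the second term.
\end{proof}

% ---------------------------------------------------------------------------
\section{Every state is a multiple of a logistic density}\label{sec:closed}

\begin{theorem}\label{thm:state}
Let $P\subset\R^n$ be a noncrossing polytope, and let $\xi$ have distinct coordinates. Then, almost
everywhere,
\[
\Psi_P=S(P)\,\psi_1^2\qquad\text{and}\qquad\Psi^*_P=S(P)\,\psi_n^2\,.
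\]
\end{theorem}
\begin{proof}
We use induction on $n$. For $n=1$, the polytope is a lattice point, and the claim is immediate. Let
$n\ge2$. By reversal, it is enough to prove the first identity for all $P$ and $\xi$. By negation, we
may assume that $\xi_1<\xi_n$\,. Both sides are linear in $\one_P$\,, the left one by
Lemma~\ref{lem:linear}. So, by Lemmas~\ref{lem:sweep} and~\ref{lem:nc}(b), it is enough to prove the
identity for $F$ and for $F+\rho$, where $F=F_1\times F_2$ as in Section~\ref{sec:comp}. By the
induction hypothesis,
\[
\Psi_{F_1}=S(F_1)\,\psi_1^2\,,\qquad\Psi^*_{F_2}=S(F_2)\,\psi_n^2\,.
\]

\emph{The product.} Proposition~\ref{prop:par} gives $\Psi_F=S(F_1)S(F_2)\,\psi_1^2=S(F)\,\psi_1^2$\,.

\emph{The product with a ray.} Put $z_i=e^{\xi_i}$ and $z=e^u$, so that
$\psi_i(u)=\sqrt{z_iz}/(z_i+z)$. Elementary integration gives
\[
\int_u^\infty\psi_n^2=\frac{z_n}{z_n+z}\,,\qquad
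\int_\R\psi_1\psi_n=\sqrt{z_1z_n}\;\frac{\xi_n-\xi_1}{z_n-z_1}\,.
\]
Also $\psi_n(u)/\psi_1(u)=\sqrt{z_n/z_1}\,(z_1+z)/(z_n+z)$. So Proposition~\ref{prop:ser} gives
\[
\Psi_{F+\rho}(u)=S(F)\,\psi_1(u)^2\Bigl(\frac{z_n}{z_n+z}+\frac{z_n(z_1+z)}{(z_n+z)(z_n-z_1)}\Bigr)
=\frac{S(F)}{1-z_1/z_n}\,\psi_1(u)^2.
\]
The sum $x([1,m])$ is a constant integer on $F$, and it equals $1$ at $e_1-e_n$\,. Hence each lattice
point of $F+\rho$ is, in a unique way, a lattice point of $F$ plus a nonnegative integer multiple of
$e_1-e_n$\,. Thus $S(F+\rho)=S(F)/(1-z_1/z_n)$, which completes the induction.
\end{proof}

% ---------------------------------------------------------------------------
\section{The counting formula}\label{sec:formula}

\subsection{The main theorem}
For a nonempty face $F$ of a noncrossing polytope $P$, let
\[
\Omega_F=\{y\in\R^n:P^{c_{\pi_F}(y)}=F\},\qquad
d\mu_{F,\xi}(y)=\prod_{i=1}^n\psi_i(y_i)\,\psi_{\pi_F(i)}(y_i)\,dy.
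\]
Both depend only on $\xi$ and the normal cone of $F$. We define
\[
\alpha(F)=\mu_{F,0}(\Omega_F).
\]
This is the probability that independent standard logistic labels select the face $F$.

\begin{theorem}\label{thm:main}
Let $P$ be a noncrossing polytope, for instance a lattice polypositroid. Then $\alpha(F)>0$ for
every nonempty face $F$, and
\[
\ehr_P(t)=\sum_F\alpha(F)\vol(F)\,t^{\dim F}.
\]
In particular, $P$ is Ehrhart positive, and so is the base polytope of every positroid.
\end{theorem}
\begin{proof}
Integrating the left state in Theorem~\ref{thm:state}, we obtain
\begin{equation}\label{eq:weighted}
\sum_{x\in P\cap\Z^n}e^{\ip\xi x}=\sum_F\mu_{F,\xi}(\Omega_F)\int_Fe^{\ip\xi x}\,dx
\end{equation}
for $\xi$ with distinct coordinates. Because $\psi_i(u)\le e^{(|\xi_i|-|u|)/2}$, dominated
convergence extends~\eqref{eq:weighted} to all $\xi$. We take $\xi=0$ and replace $P$ by $tP$. This
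leaves the weights unchanged and multiplies $\vol(F)$ by $t^{\dim F}$, which proves the formula.

The vectors $c$ with $P^c=F$ form a nonempty relatively open subset of $L_{\pi_F}^\perp$ that is
invariant under adding multiples of $e_{[n]}$\,. By Lemma~\ref{lem:arcs}(a), $\Omega_F$ is then
nonempty and open, so $\alpha(F)>0$. Finally, $P$ has faces of every dimension from $0$ to $\dim P$.
\end{proof}

Positroids are closed under direct sums and duality~\cite{ARW16}, and under repeating a column of
the matrix. So, after ordering the edges suitably, the theorem applies to the spanning-tree polytope
of every series-parallel graph.

\subsection{The weights}
Let $F$ be a nonempty face of $P$, and put $\pi=\pi_F$\,. The permutation $\kappa(i)=\pi(i)+1$ sends
the start of an arc to the element that follows its end; its cycles encode the Kreweras complement
of $\pi$. We order each cycle $K$ of $\kappa$ by declaring $i\prec j$ if $c_i<c_j$ for all $c$ with
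$P^c=F$. Let $\ext(K)$ be the number of linear extensions of this poset.

\begin{proposition}\label{prop:weights}
We have $\alpha(F)=\prod_K\ext(K)/|K|!$\,, where $K$ runs over the cycles of $\kappa$. In particular,
$n!\,\alpha(F)$ is a positive integer.
\end{proposition}
\begin{proof}
Let $c=c_\pi(y)$. Lemma~\ref{lem:arcs}(b) and $c_{\pi(i)}=c_i$ give
$c_{\kappa(i)}-c_i=y_{\kappa(i)}-y_i$\,. Hence
\begin{equation}\label{eq:cycle}
c_i-c_j=y_i-y_j\qquad\text{whenever $i$ and $j$ lie in the same cycle of $\kappa$.}
\end{equation}
A vector $c\in L_\pi^\perp$ has $P^c=F$ exactly when it strictly decreases from $F$ into each face
$F'\supset F$ of dimension $\dim F+1$. The partition $\pi_{F'}$ arises by merging two blocks $B$ and
$B'$ of $\pi$, and the condition for $F'$ is a strict inequality between the values of $c$ on $B$ and
on $B'$.

We claim that $B$ and $B'$ meet a common cycle. They do not cross, so they lie in disjoint arcs $A_i$
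and $A_j$ with $i\in B$ and $j\in B'$. The elements strictly between $\pi(i)$ and $j$ form a union $J$
of blocks, because $\pi_{F'}$ is noncrossing. If $J$ is empty, then $\kappa(i)=j$. Otherwise $J$ starts
at $\kappa(i)$, the arc of $\kappa(i)$ lies in $J$, and the rest of $J$ is again a union of blocks.
Repeating this step leads from $i$ to $j$ along $\kappa$, as claimed.

By~\eqref{eq:cycle}, $\Omega_F$ is therefore the set of $y$ with $y_i<y_j$ whenever $i\prec j$ in some
cycle. The relative orders of the labels on the different cycles are independent and uniform, which
gives the product. The last claim holds because $\prod_K|K|!$ divides $n!$\,.
\end{proof}

\subsection{A worked example}
The base polytope of the uniform matroid $U_{2,4}$ is an octahedron of volume $2/3$. The table lists
its proper faces by the type of their partition, up to rotation.
\begin{center}\small
\begin{tabular}{llccl}
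\toprule
faces & $\pi_F$ & number & $\vol(F)$ & $\alpha(F)$\\
\midrule
triangles & $123|4$ & $8$ & $1/2$ & $1/2$\\
edges & $12|3|4$ & $8$ & $1$ & $1/6$ \ (one chain of three elements)\\
edges & $13|2|4$ & $4$ & $1$ & $1/4$ \ (two chains of two elements)\\
vertices & $1|2|3|4$ & $6$ & $1$ & $1/6$ \ (two elements below two others)\\
\bottomrule
\end{tabular}
\end{center}
Theorem~\ref{thm:main} gives the known polynomial $\tfrac23t^3+2t^2+\tfrac73t+1$. The edges are all
congruent, but their weights differ according to the cyclic order.

Adding the constraint $x_1+x_2\le1$ leaves a square pyramid, which is the base polytope of a
positroid. Its four base edges have weight $1/3$. Two of its other edges have weight $1/6$, and two
have weight $1/4$. The sum is $13/6$, the linear coefficient of its Ehrhart polynomial
$(t+1)(t+2)(2t+3)/6$.

% ---------------------------------------------------------------------------
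\section{How the coefficients behave}\label{sec:coeff}

\subsection{Minkowski sums}
For lattice polytopes $P_1,\dots,P_r$\,, the number of lattice points of $t_1P_1+\dots+t_rP_r$ is a
polynomial in the nonnegative integers $t_1,\dots,t_r$\,; see~\cite{Bar08}.

\begin{corollary}\label{cor:mixed}
If $P_1+\dots+P_r$ is noncrossing, then all coefficients of this polynomial are nonnegative.
\end{corollary}
\begin{proof}
For positive $t_i$\,, the normal fan of the sum, and hence each weight, does not depend on the $t_i$\,.
The faces have the form $\sum_it_iF_i$\,, and their volumes are polynomials whose coefficients are
positive multiples of mixed volumes. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Monotonicity}
For polynomials $f$ and $g$, write $f\preceq g$ if $g-f$ has nonnegative coefficients. So far we have
used only the total mass of a state. Its mean gives the following identity.

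\begin{lemma}\label{lem:mean}
Let $R$ be a noncrossing polytope, let $\xi$ have distinct coordinates, and let $w([n])=0$. Then
\[
\sum_F\nu_\xi(F,w)\int_Fe^{\ip\xi x}\,dx=\ip\xi w\,S(R),\qquad\text{where}\qquad
\nu_\xi(F,w)=\int_{\Omega_F}\ip{c_{\pi_F}(y)}w\,d\mu_{F,\xi}(y).
\]
\end{lemma}
\begin{proof}
The left side is $\sum_\pi\int\ip{c_\pi(y)}w\,m_R(\pi,y)\,dy$. For $w=e_1-e_n$\,,
Lemma~\ref{lem:arcs}(b) turns this into $\int u\,\Psi_R(u)\,du-\int u\,\Psi^*_R(u)\,du$, which is
$(\xi_1-\xi_n)S(R)$ by Theorem~\ref{thm:state}. Rotating the coordinates gives the identity for every
$w=e_i-e_{i-1}$\,, and these vectors span the hyperplane $w([n])=0$.
\end{proof}

\begin{proposition}\label{prop:mono}
If $P\subset Q$ are lattice polytopes and $P+Q$ is noncrossing, then $\ehr_P\preceq\ehr_Q$\,.
\end{proposition}
\begin{proof}
Let $E(a,b)$ be the polynomial that counts the lattice points of $R=aP+bQ$. For positive integers $a$
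and $b$, the normal fan of $R$ is fixed, and its vertices are $v=ap_v+bq_v$\,, with vertices $p_v$ of
$P$ and $q_v$ of $Q$. Choose $\xi$ with distinct coordinates and with distinct values at the vertices
of $R$.

\emph{Localizing at a vertex.} By Brion's theorem (see~\cite{Bar08}),
\[
S(R)=\sum_ve^{\ip\xi v}\sigma_v(\xi),\qquad
\int_Fe^{\ip\xi x}\,dx=\sum_{v\in F}e^{\ip\xi v}\tau_{F,v}(\xi).
\]
Here $\sigma_v$ and $\tau_{F,v}$ are meromorphic functions that depend only on the normal fan. They
are finite at $\xi$, because $\xi$ is orthogonal to no edge. Apply Lemma~\ref{lem:mean} to $tR$ for
$t=1,2,\dots$\,. The sequences $t\mapsto e^{t\ip\xi v}$ are linearly independent, so, for each vertex
$v$ and each $w$ with $w([n])=0$,
\[
\sum_{F\ni v}\nu_\xi(F,w)\,\tau_{F,v}(\xi)=\ip\xi w\,\sigma_v(\xi).
\]

\emph{Summing over the vertices.} We take $w=q_v-p_v$\,, whose coordinates sum to $0$. If $v\in F$ and
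$R^c=F$, then $\ip cw=h_Q(c)-h_P(c)$, which is nonnegative because $P\subset Q$. Thus
\[
\nu_\xi(F):=\nu_\xi(F,q_v-p_v)=\int_{\Omega_F}(h_Q-h_P)\bigl(c_{\pi_F}(y)\bigr)\,d\mu_{F,\xi}(y)\ \ge\ 0
\]
does not depend on the vertex $v$ of $F$. Multiplying by $e^{\ip\xi v}$ and summing over $v$, we obtain
\begin{equation}\label{eq:var}
\sum_F\nu_\xi(F)\int_Fe^{\ip\xi x}\,dx
=(\partial_b-\partial_a)\sum_ve^{\ip\xi{ap_v+bq_v}}\sigma_v(\xi).
\end{equation}

\emph{The limit.} Replace $\xi$ by $\theta\xi$. The last sum in~\eqref{eq:var} has a Laurent expansion
at $\theta=0$ whose coefficients are polynomials in $(a,b)$. Its constant term agrees with $E(a,b)$ at
all positive integers, so it is $E$. As $\theta\downarrow0$, the left side of~\eqref{eq:var} converges
by dominated convergence. The right side therefore converges to its constant term, and
\[
(\partial_b-\partial_a)E(a,b)=\sum_F\nu_0(F)\vol(F).
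\]
This holds for all positive integers $a$ and $b$, hence as an identity of polynomials. The numbers
$\nu_0(F)\ge0$ do not depend on $(a,b)$, and $\vol(F)$ is a homogeneous polynomial in $(a,b)$ with
nonnegative coefficients. So, if $E_k$ is the homogeneous part of $E$ of degree $k$, then $E_k(1-s,s)$
is nondecreasing on $[0,1]$. Its values at $s=0$ and $s=1$ are the coefficients of $t^k$ in $\ehr_P$
and $\ehr_Q$\,.
\end{proof}

The sum of two polypositroids need not be a polypositroid, so we join them by a path. The convexity
used here is part of the description of the cone of polypositroids in~\cite{LP24}.

\begin{theorem}\label{thm:mono}
If $P\subset Q\subset\R^n$ are lattice polypositroids, then $\ehr_P\preceq\ehr_Q$\,. In particular,
every positroid $M$ of rank $k$ on $[n]$ satisfies $\ehr_{P_M}\preceq\ehr_{P_{U_{k,n}}}$\,.
\end{theorem}
\begin{proof}
For $s\in[0,1]$, let $P_s$ be the polytope in the hyperplane $x([n])=\text{const}$ of $Q$ defined by
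\[
x(I)\le(1-s)\,h_P(e_I)+s\,h_Q(e_I)\qquad\text{for all cyclic intervals }I.
\]
Then $P_0=P$, $P_1=Q$, and $P_s$ grows with $s$. The union and the intersection of two crossing cyclic
intervals are cyclic intervals. By both parts of Theorem~\ref{thm:cross}, every $P_s$ is a
polypositroid.

In each basic solution of this linear system, every slack is an affine function of $s$ with rational
coefficients. Cut $[0,1]$ at the zeros of those that do not vanish identically, and let $[s',s'']$ be
one of the resulting pieces. A basis that is primal and dual feasible for an objective $c$ at an
interior point of the piece remains so on the whole piece. Hence $h_{P_s}(c)$ is affine in $s$ on
$[s',s'']$, and $P_{s'}+P_{s''}=2P_{(s'+s'')/2}$ is a polypositroid.

Choose a positive integer $N$ such that $NP_s$ is a lattice polytope at every endpoint $s$ of a piece.
Applying Proposition~\ref{prop:mono} on each piece gives $\ehr_{NP}\preceq\ehr_{NQ}$\,. Dilation by $N$
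multiplies the coefficient of $t^j$ by $N^j$, so $\ehr_P\preceq\ehr_Q$\,. For the last claim, note that
$P_M\subset P_{U_{k,n}}$\,.
\end{proof}

\subsection{Outerplanar graphs}
The theorems also apply to polytopes that are not given as generalized permutohedra.

\begin{corollary}\label{cor:outer}
Let $G$ be a connected outerplanar graph with a root $0$, and let $a_{uv}\le b_{uv}$ be integers for
its edges. If the polytope
\[
\{f\in\R^{V(G)}:f_0=0,\ \ a_{uv}\le f_v-f_u\le b_{uv}\text{ for every edge }uv\}
\]
is nonempty, then it is Ehrhart positive. Relaxing the integer bounds does not decrease any
coefficient.
\end{corollary}
\begin{proof}
The constraint matrix is totally unimodular, so this is a lattice polytope. Place the vertices
$0,\dots,n-1$ around a circle so that no two edges cross, and put $x_i=f_i-f_{i-1}$ for $i\in[n]$, with
$f_n=f_0$\,. This identifies the lattice with $\{x\in\Z^n:x([n])=0\}$. Each edge gives upper bounds on
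$x(I)$ for two complementary cyclic intervals $I$, and no two of the intervals that arise cross. By
Theorem~\ref{thm:cross}, the polytope is a polypositroid, so Theorems~\ref{thm:main}
and~\ref{thm:mono} apply.
\end{proof}

The corollary does not extend to series-parallel graphs. The system $0\le f_{w_i}\le f_v\le1$ for
$1\le i\le20$ has the constraint graph $K_{1,1,20}$ and the Ehrhart polynomial
$\sum_{s=1}^{t+1}s^{20}$. This is Stanley's example of an order polytope with a negative linear
coefficient; see~\cite{LT19}.

% ---------------------------------------------------------------------------
\section{Concluding remarks}\label{sec:concl}

Theorem~\ref{thm:main} proves the conjecture of~\cite{FJS22}, and Theorem~\ref{thm:mono} proves the
upper bound conjectured in~\cite{Fer22a} for positroids. The cyclic order enters through
Lemma~\ref{lem:nc}(b), which splits each face met by the sweep into two intervals, one for each
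terminal. Some hypothesis of this kind is necessary, by the counterexamples of~\cite{Fer22b}. Our
method leaves the following questions unanswered:
\begin{itemize}[nosep]
\item whether the minimal matroid minimizes every Ehrhart coefficient among connected positroids of
given rank and size, as the lower bound proposed in~\cite{Fer22a} would predict;
\item whether spanning-tree polytopes are Ehrhart positive for all graphs, and not only for
series-parallel ones.
\end{itemize}

\end{document}
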